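\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mumin}{\overline{\mu}^{min}}
\newcommand{\mumax}{\overline{\mu}^{max}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Free curves on inseparable covers of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jovinelly, Lehmann and Riedl constructed free curves in the smooth locus of every klt Fano variety of characteristic $0$. We prove that their theorem holds in every characteristic $p>0$ after a finite purely inseparable cover, which cannot be avoided. The result applies to all strongly $F$-regular Fano pairs, and to all klt Fano pairs with a log resolution. We deduce that these varieties are rationally connected, by curves meeting the singular locus at most once.
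\end{abstract}

\maketitle

\section{Introduction}

A curve along which the tangent bundle is sufficiently positive can be moved through general points and away from any subset of codimension two. Much of the geometry of a Fano variety can be read off from such curves. For singular varieties the main difficulty is to find one that stays in the smooth locus $X^{sm}$. We use the following notion from \cite{JLR25}.

\begin{definition}
Let $C$ be a smooth projective curve and let $r\geq 0$. A morphism $f\colon C\to X^{sm}$ is \emph{$r$-free} if $\mu^{min}(f^{*}T_X)\geq 2g(C)+r$.
\end{definition}

In characteristic $0$, Jovinelly, Lehmann and Riedl proved that a dlt Fano pair carries $r$-free curves for all $r$ \cite[Theorem 1.3]{JLR25}. Z.~Xu has since shown that on a klt Fano variety these curves can be chosen rational \cite{Xu26}. J.~Xu and Z.~Xu showed that they can also be made to pass through any finite set of smooth points \cite{XX26}.

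In characteristic $p$ these statements are false. Koll\'ar's cyclic covers \cite{Kol95} give counterexamples, and so do toric surfaces (Example \ref{exam:toric}). There is even a smooth Fano fourfold with no free rational curve; see \cite[Section 1.1]{JLR26}. On the positive side, \cite[Theorem 1.7]{JLR25} constructs $r$-free curves under the assumption that $T_X$ has positive minimal slope. The work closest to ours is \cite[Theorems 1.2 and 1.3]{JLR26}, where it is shown that a globally $F$-regular variety acquires $1$-free curves on a purely inseparable cover. That proof relies on a global Frobenius splitting, which many smooth Fano varieties do not have.

\subsection{Main results: free curves}

We show that no global splitting is needed. A condition on the singularities suffices.

\begin{theorem}\label{theo:main}
Let $(X,\Delta)$ be a projective pair of dimension $n\geq1$ over an algebraically closed field of characteristic $p>0$, with $-(K_X+\Delta)$ nef and big. Assume that either
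\begin{enumerate}
\item[(a)] $(X,\Delta)$ is strongly $F$-regular, or
\item[(b)] $(X,\Delta)$ is klt and has a projective log resolution.
\end{enumerate}
Let $H$ be an ample divisor. Then there are a normal variety $Y$ and a finite surjective purely inseparable morphism $\pi\colon Y\to X$ such that
\[
\mu^{min}_{(\pi^*H)^{n-1}}(T_Y)>0 .
\]
Moreover, there is a curve $C$ which admits, for every $r\geq 0$, an $r$-free morphism to $Y$ with image in $Y^{sm}\cap\pi^{-1}(X^{sm})$.
\end{theorem}

There is no restriction on $p$ or $n$. The theorem applies to every smooth Fano variety, and by \cite{CP} to every klt Fano pair of dimension at most three. In characteristic $0$ log resolutions exist and purely inseparable covers are trivial, so the corresponding statement is the theorem of \cite{JLR25}. The conclusion fails for log canonical pairs (Example \ref{exam:cone}).

\subsection{Main results: rational curves and fundamental groups}

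In characteristic $p$, rational \emph{chain} connectedness was proved for smooth Fano varieties in \cite{Cam92,KMM92}, for klt Fano threefolds with $p>5$ in \cite{GNT19}, and for globally $F$-regular varieties in \cite{JLR26}. Theorem \ref{theo:main} leads to irreducible connecting curves, with control on how they meet the singularities.

\begin{theorem}\label{theo:rc}
Let $(X,\Delta)$ be as in Theorem \ref{theo:main}. Two general points of $X$ lie in the image of a morphism $\mathbb{A}^1\to X^{sm}$. In particular $X$ is rationally connected.
\end{theorem}

Purely inseparable covers do not change the \'etale topology, so the main application in \cite{JLR25} carries over as well. For globally $F$-regular varieties the following is due to \cite{CRST18}.

\begin{corollary}\label{coro:pi1}
Let $(X,\Delta)$ be as in Theorem \ref{theo:main}. Then the \'etale fundamental group of $X^{sm}$ is finite.
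\end{corollary}

The strongest statement one could hope for is that $C$ can be taken to be $\PP^1$ in Theorem \ref{theo:main}, for every klt Fano pair. We do not prove this. Our free curves may have positive genus, the rational curves of Theorem \ref{theo:rc} are not shown to be free, and in case (b) we use the resolution.

\subsection{Strategy}

As in \cite{She10,JLR26}, we pass repeatedly to covers defined by foliations. For globally $F$-regular varieties, \cite{JLR26} uses $F$-splitting techniques to show that this process stops. We use a different argument. In Section \ref{sect:cover} we show that if no cover has positive tangent sheaf, then there are covers carrying effective divisors of very small degree, along which pushing forward barely lowers slopes. In Section \ref{sect:levels} we use the trace of Frobenius to show that a Fano variety has no such covers. Section \ref{sect:rational} constructs rational curves by the weighted jet method of \cite{DGGSWX26,CT26}.

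\section{Preliminaries}

The ground field $k$ is algebraically closed of characteristic $p>0$. The symbols $q,q_0,q_1$ always denote powers of $p$. A pair $(X,\Delta)$ consists of a normal variety and an effective $\mathbb{Q}$-divisor such that $K_X+\Delta$ is $\mathbb{Q}$-Cartier. Until the end of Section \ref{sect:cover}, $X$ is a normal projective variety of dimension $n\geq1$ and $H$ is a very ample divisor on it.

\subsection{Covers and slopes}

A \emph{cover} is the normalization $\pi\colon Y\to X$ of $X$ in a finite subextension of the perfect closure $k(X)^{perf}$. For a Weil divisor $D$ on $Y$ we set
\[
\deg D=\frac{D\cdot(\pi^*H)^{n-1}}{\deg\pi}.
\]
This is unchanged by pulling back to a further cover, and we often omit such pullbacks from the notation. When discussing slopes we ignore closed subsets of codimension at least two. We may therefore treat varieties as smooth, finite morphisms as flat, and torsion-free sheaves as locally free.

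Let $Y^{1/q}$ be the cover with function field $k(Y)^{1/q}$. It is abstractly isomorphic to $Y$. A sheaf $\cE$ on $Y$ and a section $s$ correspond to a sheaf $\cE^{1/q}$ on $Y^{1/q}$ and a section $s^{1/q}$, and $\deg\cE^{1/q}=\frac1q\deg\cE$.

We use two results of Langer. For $\cE$ torsion-free and $q\gg0$, the Harder--Narasimhan factors of the pullback of $\cE$ to $Y^{1/q}$ are strongly semistable. Also, a tensor product of strongly semistable sheaves is strongly semistable modulo torsion. See \cite{Lan04}, and for normal varieties \cite{Lan24} and the proof of \cite[Theorem 2.6]{JLR25}.

Thus the generic fiber $\cE\otimes_{k(Y)} k(X)^{perf}$ has a limiting Harder--Narasimhan filtration $\cE^{\geq\lambda}$, $\lambda\in\mathbb{R}$. By the \emph{slopes} of $\cE$ we mean the slopes of this filtration, counted with multiplicity:
\[
\mumin(\cE)=\mu_1(\cE)\leq\dots\leq\mu_{\operatorname{rk}\cE}(\cE)=\mumax(\cE).
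\]
These filtrations are preserved by homomorphisms and are compatible with duals and tensor products. Pulling back by the absolute Frobenius $F$ multiplies the indices by $p$. If $\mumin(\cE)>0$, then the usual minimal slope is positive too.

The sum $\mu_1+\dots+\mu_j$ is the least degree of a rank $j$ quotient on any cover. Hence an exact sequence $0\to\cE'\to\cE\to\cE''\to0$ gives
\begin{equation}\label{eq:extension}
(\mu_1+\dots+\mu_j)(\cE)\geq(\mu_1+\dots+\mu_j)(\cE'\oplus\cE'').
\end{equation}

For a Cartier divisor $L$ on $X$, let $\cP_q(L)$ be the pushforward to $X$ of $\OO_X(L)^{1/q}$.

\begin{lemma}\label{lemm:embed}
There is a Cartier divisor $M$ on $X$ such that, for all $q$ and all $0\leq m\leq q$, the sheaf $\cP_q(mH)$ embeds in a direct sum of copies of $\OO_X(M)$. Every cover $Y$ satisfies $\deg T_Y\leq\deg T_X+\deg M$.
\end{lemma}

\begin{proof}
Choose a finite morphism $\nu\colon X\to\PP^n$ with $\nu^*\OO(1)=\OO_X(H)$. Embed $\nu_*\OO_X$ in a sum of copies of $\OO(b)$, with $b\geq0$. On $\PP^n$ the pushforward of $\OO(m+b)^{1/q}$ is a sum of line bundles of degree at most $(m+b)/q\leq b+1$. So $\nu_*\cP_q(mH)$ embeds in a sum of copies of $\OO(b+1)$. By adjunction, $\cP_q(mH)$ embeds in a sum of copies of the $\OO_X$-module $\mathcal{H}om(\nu_*\OO_X,\OO(b+1))$. This module is torsion-free of rank one, so it embeds in some $\OO_X(M)$.

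For a cover $Y$ we have $\pi_*\OO_Y\subset\cP_q(0)$ for some $q$, so there is a nonzero map $\pi_*\OO_Y\to\OO_X(M)$. By duality $K_Y-\pi^*K_X+\pi^*M$ has a nonzero section, and so has nonnegative degree.
\end{proof}

We fix $\nu$ and $M$ from now on.

\subsection{Foliations}

A \emph{foliation} on a cover $Y$ is a saturated subsheaf $\cF\subset T_Y$ closed under brackets and $p$th powers. Its normal sheaf is $\cN=T_Y/\cF$. We recall some facts from \cite{Eke87}.

Let $g\colon Y\to Y/\cF$ be the quotient and let $r=\operatorname{rk}\cF$. In codimension one, $Y$ is locally obtained from $Y/\cF$ by adjoining the $p$th roots of $r$ functions. For a torsion-free sheaf $\cE$ on $Y$, the powers of the ideal of the diagonal therefore filter $g^*g_*\cE$ with graded pieces
\begin{equation}\label{eq:canonical}
T^j(\cF^\vee)\otimes\cE,\qquad 0\leq j\leq r(p-1).
\end{equation}
Here $T^j$ is the degree $j$ part of the symmetric algebra modulo $p$th powers of linear forms. It is a quotient of the $j$th tensor power, and it also embeds in that tensor power by symmetrization. So the slopes of $T^j(\cF^\vee)$ lie between $-j\mumax(\cF)$ and $-j\mumin(\cF)$.

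Let $Y_\cF$ be the cover with function field $k(Y/\cF)^{1/p}$. It lies between $Y^{1/p}$ and $Y$. Taking $p$th roots in Ekedahl's sequence $0\to\cN\to g^*T_{Y/\cF}\to F^*\cF\to0$ gives an exact sequence on $Y^{1/p}$:
\begin{equation}\label{eq:ekedahl}
0\to\cN^{1/p}\to T_{Y_\cF}\to\cF\to0 .
\end{equation}
The morphism $Y_\cF\to Y$ is the quotient by a foliation whose pullback to $Y^{1/p}$ is $\cN^{1/p}$.

\begin{definition}
The \emph{loss} of a cover $\pi\colon Y\to X$ is the least $\ell(Y)\in[0,\infty]$ such that
\[
\mumin(\pi_*\cE)\geq\mumin(\cE)-\ell(Y)
\]
for every nonzero torsion-free sheaf $\cE$ on $Y$.
\end{definition}

Clearly $\ell(X)=0$. Applying \eqref{eq:canonical} to $Y_\cF\to Y$, we find for $\cN\neq0$ that
\begin{equation}\label{eq:loss}
\ell(Y_\cF)\leq\ell(Y)+n\max\{0,\mumax(\cN)\}.
\end{equation}

\subsection{$F$-singularities}

We need three standard facts about strongly $F$-regular pairs \cite{HW02,SS10}.
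\begin{enumerate}
\item[(F1)] If $(X',\Gamma)$ is strongly $F$-regular and $B$ is an effective Weil divisor, then for all $q\gg0$ the trace map
\[
\OO_{X'}\big((1-q)K_{X'}-\lceil(q-1)\Gamma\rceil-B\big)^{1/q}\to\OO_{X'}
\]
is surjective. In particular $\OO_{X'}\to\OO_{X'}(B)^{1/q}$ splits locally.
\item[(F2)] Adding a sufficiently small multiple of an effective divisor to $\Gamma$ preserves strong $F$-regularity.
\item[(F3)] An SNC pair with coefficients in $[0,1)$ is strongly $F$-regular.
\end{enumerate}

\subsection{Free curves}

\begin{theorem}[{\cite[Theorems 1.7, 1.8 and Proposition 2.7]{JLR25}}]\label{theo:jlr}
Let $Y$ be a normal projective variety of dimension $n$.
\begin{enumerate}
\item If $\mu^{min}_{A^{n-1}}(T_Y)>0$ for an ample divisor $A$, then some curve $C$ has $r$-free morphisms to $Y$ for all $r\geq0$.
\item The deformations of an $r$-free curve dominate $Y$. A general one is $r$-free and avoids any given closed subset of codimension at least two.
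\item If $Y$ has a $1$-free curve, then $\pi_1^{et}(Y^{sm})$ is finite.
\end{enumerate}
\end{theorem}

\section{Divisors of small degree}\label{sect:levels}

In this section we show that on a cover of a Fano variety, an effective divisor of small degree has degree less than twice the loss. The tool is a filtration on the sections of line bundles.

\subsection{The level of a section}

Let $\rho\colon X'\to X$ be a projective birational morphism with $X'$ normal. It is an isomorphism over the complement of a codimension two subset of $X$. We assign slopes to sheaves on $X'$ by restricting to this open set. For a Cartier divisor $L$ on $X'$ we again write $\cP_q(L)$ for the $\OO_{X'}$-module $\OO_{X'}(L)^{1/q}$.

\begin{definition}
For $s\in H^0(X',L)$ set
\[
h_q(s)=q\cdot\sup\{\lambda\mid s^{1/q}\in\cP_q(L)^{\geq\lambda}\}.
\]
This is finite unless $s=0$. The \emph{level} of $s$ is $h(s)=\inf_q h_q(s)$.
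\end{definition}

\begin{lemma}\label{lemm:level}
The following properties hold.
\begin{enumerate}
\item $h_q(s)\geq h_{pq}(s)\geq0$.
\item The sections of $L$ with $h_q\geq a$ form a subspace, and $h(st)\geq h(s)+h(t)$.
\item For any homomorphism $\phi\colon\cP_{q_1}(L)\to\OO_{X'}(L')$ we have $h_q(\phi(s^{1/q_1}))\geq h_{qq_1}(s)/q_1$.
\item Pulling back a section from $X$ does not change its level. Neither does multiplying by the equation of an effective $\rho$-exceptional Cartier divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), raising to the $p$th power defines a homomorphism $F^*\cP_{pq}(L)\to\cP_q(L)$, and $s^{1/q}$ defines a homomorphism $\OO_{X'}\to\cP_q(L)$. The first claim of (2) holds because $k$ is perfect, and the second follows from the multiplication $\cP_q(L)\otimes\cP_q(L')\to\cP_q(L+L')$. For (3) use $\phi^{1/q}\colon\cP_{qq_1}(L)\to\cP_q(L')$. Finally, the operations in (4) are isomorphisms in codimension one on $X$.
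\end{proof}

For example, every nonzero section on $\PP^1$ has level $0$, while on an elliptic curve a nonzero section of $L$ has level $\deg L$.

\subsection{Levels on a Fano variety}

The next proposition is the only place where the hypotheses on $(X,\Delta)$ are used. Its last two steps follow the Frobenius trace method of \cite{Sch14,Pat14}.

\begin{proposition}\label{prop:levelzero}
Let $(X,\Delta)$ be as in Theorem \ref{theo:main}. Then every nonzero section of a Cartier divisor on $X$ has level $0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a surjective trace map.} Let $\rho\colon X'\to X$ be the identity in case (a) and a projective log resolution in case (b). Write
\[
K_{X'}+\Delta^+-\Delta^-=\rho^*(K_X+\Delta),
\]
where $\Delta^{\pm}$ are effective without common components. Then $\Delta^-$ is $\mathbb{Q}$-Cartier and $\rho$-exceptional, and $(X',\Delta^+)$ is strongly $F$-regular by assumption or by (F3). By Kodaira's lemma and (F2), there is $\Gamma\geq\Delta^+$ such that $(X',\Gamma)$ is a strongly $F$-regular pair and $\Delta^--(K_{X'}+\Gamma)$ is ample.

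Choose $r>0$ such that $r(K_{X'}+\Gamma)$ and $r\Delta^-$ are Cartier. Choose a Cartier divisor $D_0$ such that $B_i=-\lceil i(K_{X'}+\Gamma)\rceil-D_0$ is effective for $0\leq i<r$. Given $q$, write $q-1=jr+i$ with $0\leq i<r$, and set
\[
D=D_0-jr(K_{X'}+\Gamma)=(1-q)K_{X'}-\lceil(q-1)\Gamma\rceil-B_i,\qquad E=jr\Delta^- .
\]
Both divisors are Cartier. Fix $q>1$ so large that $N=D+E$ is ample and (F1) gives a surjection
\[
\phi\colon\cP_q(D)\to\OO_{X'}.
\]

\emph{Step 2: spreading a section of positive level.} Suppose that $0\neq s\in H^0(X',L)$ has $h(s)>0$. By (F1) there is $q_1$ such that evaluation at $s^{1/q_1}$ is a surjection
\[
\mathcal{H}om(\cP_{q_1}(L),\OO_{X'})\to\OO_{X'}.
\]
Choose $b>0$ such that the source is globally generated after twisting by $bN$. The sections $\psi(s^{1/q_1})$, for $\psi\colon\cP_{q_1}(L)\to\OO_{X'}(bN)$, then form a basepoint free subspace $W'\subset H^0(bN)$. By Lemma \ref{lemm:level}(3), all of them have level at least $a'=h(s)/q_1>0$.

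\emph{Step 3: a stable linear system.} Choose a very ample divisor $A$ on $X'$ with $D+(q-1)A$ ample, and put $P=(n+1)A$. Let $n_j=(q^j-1)/(q-1)$. Iterating $\phi$ and twisting by $P$ gives surjections
\[
\phi_j\colon\cP_{q^j}(n_jD+q^jP)\to\OO_{X'}(P),
\]
and $\phi_{j+1}$ factors through $\phi_j$. For $1\leq i\leq n$ we have
\[
n_jD+q^j(P-iA)=(n+1-i)A+n_j\big(D+(q-1)(n+1-i)A\big).
\]
By Serre vanishing this divisor has no higher cohomology for $j\gg0$. So the source of $\phi_j$ is $0$-regular with respect to $A$, hence globally generated. The images of the $\phi_j$ on global sections decrease with $j$. They therefore stabilize to a basepoint free subspace $W\subset H^0(P)$. Let $a\in[0,\infty)$ be the infimum of $h$ on $W$.

\emph{Step 4: the contradiction.} Put $N'=N+(q-1)P$, an ample divisor. The products $W'\cdot W^{b(q-1)}$ span a basepoint free subspace $W''\subset H^0(bN')$ on which $h\geq a'+b(q-1)a$. The module $\bigoplus_{m\geq0}H^0(P+mN')$ is finitely generated over $\operatorname{Sym}W''$. By Lemma \ref{lemm:level}(1) and (2), there is thus a constant $c$ such that, for all $m$,
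\[
h\geq\Big(\frac mb-c\Big)\big(a'+b(q-1)a\big)\qquad\text{on } H^0(P+mN').
\]
We have $n_jD+q^jP+n_jE=P+n_jN'$. By Lemma \ref{lemm:level}(4) the bound with $m=n_j$ also holds on $H^0(n_jD+q^jP)$. Apply $\phi_j$ and Lemma \ref{lemm:level}(3), and let $j\to\infty$. Since $n_j/q^j\to1/(q-1)$, every element of $W$ has level at least
\[
a+\frac{a'}{b(q-1)}.
\]
This contradicts the definition of $a$.
\end{proof}

\subsection{Excluding small divisors}

\begin{proposition}\label{prop:nosmall}
Suppose that every nonzero section of $M$ has level $0$. Then there is $\delta_0>0$ with the following property. If $D\neq0$ is an effective Weil divisor on a cover $Y$ and $\deg D<\delta_0$, then $\deg D<2\ell(Y)$.
\end{proposition}

\begin{proof}
The subspaces $\{h_q\geq\frac1{2p}\}$ of $H^0(X,M)$ decrease with $q$ and have zero intersection. So one of them is zero, say for $q=q_0$. Put $\delta_0=1/(pq_0)$.

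Suppose that $\delta=\deg D$ satisfies $2\ell(Y)\leq\delta<\delta_0$. Choose $q$ with $k(Y)\subset k(X)^{1/q}$. The pullback of $D$ to $X^{1/q}$ corresponds to an effective Weil divisor $D'$ on $X$, of degree $m=q\delta\in\mathbb{Z}_{>0}$. The divisor $\nu^*\nu_*D'\geq D'$ is cut out by a section $s\in H^0(X,mH)$. Multiplication by $s^{1/q}$ gives a homomorphism
\[
\pi_*\OO_Y(D)\to\cP_q(mH),\qquad 1\mapsto s^{1/q}.
\]
All slopes of the source are at least $\delta-\ell(Y)\geq\delta/2$. Hence $h_q(s)\geq m/2$.

Choose $q_1$ with $m\leq q_1<pm$. Then $q/q_1>1/(p\delta)>q_0$. By Lemma \ref{lemm:embed} there is $\phi\colon\cP_{q_1}(mH)\to\OO_X(M)$ with $t=\phi(s^{1/q_1})\neq0$. Lemma \ref{lemm:level} gives
\[
h_{q_0}(t)\geq h_{q/q_1}(t)\geq\frac{m}{2q_1}>\frac1{2p},
\]
contrary to the choice of $q_0$.
\end{proof}

\section{Existence of free curves}\label{sect:cover}

We now prove the following criterion, which holds for any normal projective variety.

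\begin{theorem}\label{theo:criterion}
Suppose that every nonzero section of a Cartier divisor on $X$ has level $0$. Then some cover $Y$ satisfies $\mumin(T_Y)>0$.
\end{theorem}

\subsection{Removing negative slopes}

The first lemma is a quantitative form of the argument in \cite[Theorem 3.3]{JLR26}.

\begin{lemma}\label{lemm:gap}
Let $Y$ be a cover and let $b<\min\{a,2a,pa\}$. Suppose that no slope of $T_Y$ lies in the interval $(b,a)$. Then at least one of the following holds:
\begin{enumerate}
\item $T_Y^{\geq a}$ is defined over $k(Y)$ and is a foliation on $Y$;
\item $Y$ has a foliation with $\cN\neq0$ and $\mumax(\cN)\leq b-a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be minimal such that $T_Y^{\geq a}$ is defined over $k(Y)^{1/q}$. It gives a saturated subsheaf $\mathcal{W}$ of the pullback of $T_Y$ to $Y^{1/q}$. Let $\mathcal{Q}$ be the quotient. The slopes of $\mathcal{W}$ are at least $a$ and those of $\mathcal{Q}$ are at most $b$.

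Suppose $q=1$. The bracket $\mathcal{W}\otimes\mathcal{W}\to\mathcal{Q}$ vanishes since $2a>b$. The $p$th power then defines a homomorphism $F^*\mathcal{W}\to\mathcal{Q}$, which vanishes since $pa>b$. So (1) holds.

Suppose $q>1$. A derivation $\partial$ of $k(Y)^{1/q}$ acts on $T_Y\otimes k(Y)^{1/q}$ as $1\otimes\partial$. This induces a homomorphism
\[
T_{Y^{1/q}}\to\mathcal{H}om(\mathcal{W},\mathcal{Q}).
\]
It is nonzero, by Cartier descent and the minimality of $q$. Its kernel consists of the derivations preserving $\mathcal{W}$, so it is a foliation on $Y^{1/q}$. Write it as $\cF^{1/q}$ for a foliation $\cF$ on $Y$. Then $\cN^{1/q}$ embeds in $\mathcal{H}om(\mathcal{W},\mathcal{Q})$, so $\mumax(\cN)\leq q(b-a)\leq b-a$.
\end{proof}

\begin{definition}
A sequence of covers $(Y_i)$ is \emph{admissible} if $\ell(Y_i)\to0$ and each $\mu_j(T_{Y_i})$ converges to a nonnegative real number $\lambda_j$.
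\end{definition}

By Lemma \ref{lemm:embed}, $\deg T_Y$ is bounded above. So any sequence with $\ell(Y_i)\to0$ and $\liminf\mumin(T_{Y_i})\geq0$ has bounded slopes, and has an admissible subsequence.

\begin{lemma}\label{lemm:admissible}
Admissible sequences exist.
\end{lemma}

\begin{proof}
Set $Y_0=X$. Given $Y_i$, let $\epsilon_i=\max\{0,-\mumin(T_{Y_i})\}$. If $\epsilon_i=0$, put $Y_{i+1}=Y_i$. Otherwise consider the $n$ disjoint intervals
\[
\big(-\epsilon_i/(2p)^{j},\,-\epsilon_i/(2p)^{j+1}\big),\qquad 0\leq j<n.
\]
None contains the slope $-\epsilon_i$, so one of them contains no slope of $T_{Y_i}$. Apply Lemma \ref{lemm:gap} to this interval. In both cases we get a foliation $\cF$ with $\cN\neq0$ and $\mumax(\cN)\leq-\epsilon_i/(2p)^n$. Put $Y_{i+1}=(Y_i)_\cF$. By \eqref{eq:ekedahl},
\[
\deg T_{Y_{i+1}}-\deg T_{Y_i}=-\Big(1-\frac1p\Big)\deg\cN\geq\frac{\epsilon_i}{2(2p)^n}.
\]
The degrees are bounded above, so $\epsilon_i\to0$. By \eqref{eq:loss} every $Y_i$ has loss $0$.
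\end{proof}

\subsection{Finding small divisors}

The rank estimate in the next proof is a finite order version of the slope argument for algebraicity of leaves in \cite{Bos01,BM16}.

\begin{lemma}\label{lemm:small}
For every $c>0$ there are constants $\gamma_1,\gamma_2>0$ with the following property. Let $r<n$, and let $Y_0,\dots,Y_e$ be covers with $Y_{j+1}=(Y_j)_{\cF_j}$, where each foliation $\cF_j$ has rank $r$ and all its slopes are at least $c$. Then $Y_e$ carries an effective Weil divisor $D$ with
\[
\gamma_1/p^e\leq\deg D\leq\gamma_2/p^e.
\]
\end{lemma}

\begin{proof}
Let $d=\deg H$. Fix $m>0$ so large that $V=H^0(X,mH)$ satisfies
\[
\dim V>2(J+1)^{n-1},\qquad\text{where } J=2md/c .
\]
Let $\mathcal{M}$ be the kernel of $V\otimes\OO_X\to\OO_X(mH)$. On any cover, a saturated subsheaf of $V\otimes\OO$ of nonnegative degree has a globally generated quotient of degree $0$. Its Pl\"ucker coordinates are then constant, so it is spanned by a subspace of $V$. No nonzero element of $V$ lies in $\mathcal{M}$. Therefore $\gamma_1=-\mumax(\mathcal{M})$ is positive. Put $\gamma_2=md\dim V$.

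Let $q=p^e$ and $Z_j=Y_j^{1/p^{e-j}}$. Then $Z_0=Y_0^{1/q}$ and $Z_e=Y_e$. Moreover $Z_{j+1}$ is the quotient of $Z_j$ by the foliation $\mathcal{G}_j=\cF_j^{1/p^{e-j}}$, whose slopes are at least $cp^j/q$. Let $g\colon Z_0\to Y_e$ be the composition. Let $\mathcal{L}$ be the pullback of $\OO_X(mH)^{1/q}$ to $Z_0$.

Applying \eqref{eq:canonical} $e$ times, we filter $g^*g_*\mathcal{L}$ with graded pieces
\[
\mathcal{L}\otimes\bigotimes_{j=0}^{e-1}T^{a_j}(\mathcal{G}_j^\vee).
\]
Call $w=\sum p^ja_j$ the weight of such a piece. Its slopes are at most $(md-cw)/q$. By $p$-adic expansion, the monomial bases of the pieces of weight $w$ are together indexed by the $\alpha\in\{0,\dots,q-1\}^r$ with $|\alpha|=w$. So the pieces of weight at most $J$ have total rank at most $(J+1)^{n-1}$.

Let $\cE$ and $\mathcal{K}$ be the image and kernel of $V^{1/q}\otimes_k\OO_{Y_e}\to g_*\mathcal{L}$. Give $g^*\cE$ the induced filtration. Let $R_1$ be the total rank of its pieces of weight at most $J$, and $R_2$ that of the others. The former have slope at most $md/q$ and the latter at most $-md/q$. Since $\cE$ is globally generated,
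\[
0\leq\deg\cE\leq(R_1-R_2)\frac{md}q\leq\frac{\gamma_2}q .
\]
In particular $\operatorname{rk}\cE\leq2R_1<\dim V$, so $\mathcal{K}\neq0$. On $Z_0$ the sheaf $\mathcal{K}$ is contained in $\mathcal{M}^{1/q}$. Hence $\deg\cE=-\deg\mathcal{K}\geq\gamma_1/q$. Take for $D$ the divisor of a nonzero section of $\det\cE$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{theo:criterion}]
Choose an admissible sequence $(Y_i)$ for which the number $z$ of vanishing limit slopes is as small as possible. If $z=0$, then $Y_i$ has the required property for $i\gg0$. Suppose that $z\geq1$. Fix $c>0$ such that all nonzero limit slopes are at least $2c$.

For $i\gg0$ the sheaf $T_{Y_i}$ has no slope in $(c/2,c)$, and all its slopes exceed $-c/2$. So the second alternative of Lemma \ref{lemm:gap} is impossible, and $\cF_i=T_{Y_i}^{\geq c}$ is a foliation of rank $n-z$. The slopes of its normal sheaf tend to $0$.

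Put $Y_i'=(Y_i)_{\cF_i}$. By \eqref{eq:loss} we have $\ell(Y_i')\to0$. By \eqref{eq:extension} and \eqref{eq:ekedahl} we have $\liminf\mumin(T_{Y_i'})\geq0$. After passing to a subsequence, $(Y_i')$ is therefore admissible, say with limit slopes $\lambda_j'$. The minimality of $z$ forces $\lambda_1'=\dots=\lambda_z'=0$. If $z<n$, then \eqref{eq:extension} with $j=z+1$ gives
\[
\lambda'_{z+1}=\lambda_1'+\dots+\lambda_{z+1}'\geq\lambda_{z+1}\geq2c .
\]
Thus $(Y_i')$ has the same properties as $(Y_i)$, with the same $z$ and $c$, and the construction can be repeated.

For any $e$ and any $\eta>0$, we obtain in this way a tower of length $e$ as in Lemma \ref{lemm:small}, with $r=n-z$, whose last cover has loss at most $\eta$. Let $\delta_0$ be as in Proposition \ref{prop:nosmall}. First choose $e$ with $\gamma_2/p^e<\delta_0$, and then take $\eta=\gamma_1/(2p^e)$. The divisor given by Lemma \ref{lemm:small} satisfies $2\eta\leq\deg D<\delta_0$. This contradicts Proposition \ref{prop:nosmall}.
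\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We may assume that $H$ is very ample. Proposition \ref{prop:levelzero} and Theorem \ref{theo:criterion} give the cover $Y$. The curves are provided by Theorem \ref{theo:jlr}(1) and (2), since $\pi^{-1}(X\smallsetminus X^{sm})$ has codimension at least two.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:pi1}]
Let $U=Y^{sm}\cap\pi^{-1}(X^{sm})$. The morphism $U\to\pi(U)$ is a universal homeomorphism, so it induces an isomorphism of \'etale fundamental groups. By purity of the branch locus, so do the inclusions $U\subset Y^{sm}$ and $\pi(U)\subset X^{sm}$. Now apply Theorem \ref{theo:jlr}(3).
\end{proof}

\section{Rational curves}\label{sect:rational}

Theorem \ref{theo:rc} follows by applying the next proposition to $U=Y^{sm}\cap\pi^{-1}(X^{sm})$ and composing with $\pi$.

\begin{proposition}\label{prop:a1}
Let $U$ be a smooth open subset of a projective variety $Y$ of dimension $n\geq1$. If $U$ contains a $1$-free curve, then there are a variety $T$ and a morphism $\mathbb{A}^1\times T\to U$ such that evaluation at $0$ and $1$ gives a dominant map $T\to U\times U$.
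\end{proposition}

Over $\mathbb{C}$, the construction of rational curves from weighted jets is due to \cite{DGGSWX26}. Chen and Tseng \cite{CT26} used it to produce curves meeting a boundary at most once. Steps 1 and 4 below follow these papers. To show that the curves through one point dominate $U$, we add an upper bound in Step 2 and combine it with the cutting argument behind S.~Zhang's inequality on successive minima \cite{Zha95}.

\begin{proof}
Let $f\colon C\to U$ be the geometric generic member of the family of deformations of the given curve. We work over its algebraically closed field of definition. Let $K$ be the function field of $C$. By Theorem \ref{theo:jlr}(2), the point $u\in U(K)$ given by $f$ lies over the generic point of the original $U$. By spreading out, it suffices to find a $K$-variety $Z^\circ$ and a morphism $\mathbb{A}^1\times Z^\circ\to U_K$ which equals $u$ at $0$ and is dominant at $1$.

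\emph{Step 1: the jet bundle.} Embed $Y$ in a projective space with coordinates $x_l$, and let $\delta\geq1$ bound the degrees of generators of its ideal. Put $\mathcal{A}=f^*\OO(1)$ and $a=\deg\mathcal{A}>0$. Let $W\to U\times C$ be the $\mathbb{G}_m$-torsor of isomorphisms between $\OO_U(1)$ and $\mathcal{A}$. The $x_l$ become sections of $\mathcal{A}$ on $W$. Locally over $C$ they identify $W$ with the punctured affine cone over $U$. The morphism $W\to C$ is smooth and has a tautological section lifting $f$.

The conormal bundle of this section contains $f^*\Omega_U$, with trivial quotient. Since $f$ is $1$-free, $f^*T_U$ stays globally generated after twisting down by a point. The same then holds for its quotients, so $f^*T_U$ is an iterated extension of line bundles of positive degree. Thus the conormal bundle has an increasing filtration with line bundle quotients $\mathcal{L}_1,\dots,\mathcal{L}_{n+1}$ of degrees $-d_1,\dots,-d_{n+1}$, where
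\[
d_1,\dots,d_n\geq1,\qquad d_{n+1}=0.
\]
Put $d=\sum d_i$. Locally over $C$, choose relative \'etale coordinates $z_1,\dots,z_{n+1}$ that vanish on the section and are adapted to the filtration. We take $z_1,\dots,z_n$ to come from $U\times C$.

Fix a large integer $m$. Let $\operatorname{Spec}\cR\to C$ be the scheme of relative $m$-jets of $W$ based at the section. Writing $z_i=\sum_{j=1}^m z_{ij}t^j$, we see that $\cR$ is locally a polynomial algebra in the $z_{ij}$. It is graded by giving $z_{ij}$ weight $j$. Let $P=\operatorname{Proj}\cR$, of dimension $(n+1)m$. Let $\xi$ be the relatively ample $\mathbb{Q}$-Cartier class of $\OO_P(1)$, and let $\Phi$ be the class of a fiber of $P\to C$. For a closed subvariety $Z\subset P$ of dimension $N$ that dominates $C$, define
\[
S(Z)=-\frac{\xi^N\cdot Z}{\xi^{N-1}\cdot\Phi\cdot Z}.
\]
Let $\widehat{Z}$ be the affine cone over its generic fiber. It is a $K$-variety of dimension $N$.

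\emph{Step 2: an upper bound.} Put $\theta_m=\sum_{j=1}^m1/j$. We claim that $S(P)=d\theta_m$, and that for each $Z$ there is a set $\sigma$ of variables, algebraically independent on $\widehat{Z}$, such that
\begin{equation}\label{eq:upper}
S(Z)\leq\sum_{z_{ij}\in\sigma}\frac{d_i}j .
\end{equation}

Order the variables first by $j$ and then by $i$. A change of adapted coordinates replaces $z_{ij}$ by a unit multiple plus a polynomial in smaller variables. So the lexicographic order, with larger variables dominating, defines a global filtration of the weight $w$ part $\cR_w$. The monomial $\prod z_{ij}^{\alpha_{ij}}$ contributes the line bundle $\bigotimes\mathcal{L}_i^{\alpha_{ij}}$.

Let $\cR_w(Z)$ be the quotient of $\cR_w$ by the ideal of $Z$. Call a monomial \emph{standard} if it is not in the initial ideal of $\widehat{Z}$. In the induced filtration of $\cR_w(Z)$, the standard monomials contribute the same line bundles and the others contribute torsion sheaves. Hence
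\[
-\deg\cR_w(Z)\leq\sum_{\alpha\text{ standard of weight }w}\ \sum_{i,j}\alpha_{ij}d_i,
\]
with equality for $Z=P$. By Riemann--Roch, for large divisible $w$ the slope of $\cR_w(Z)$ is $-S(Z)w/N+o(w)$.

The standard monomials form a finite disjoint union of sets $z^\beta\cdot\{\text{monomials in }\sigma\}$. Each $\sigma$ that occurs is algebraically independent on $\widehat{Z}$, because all monomials in $\sigma$ are standard. The sets with $|\sigma|<N$ are negligible as $w\to\infty$. If $|\sigma|=N$, the average exponent of $z_{ij}\in\sigma$ in weight $w$ is $w/(Nj)+o(w)$. Both claims follow.

\emph{Step 3: a subvariety with many negative curves.} Put $\epsilon=\delta a/m$. Among the subvarieties dominating $C$ that satisfy
\[
S(Z)\geq d\theta_m-2\epsilon(\dim P-\dim Z),
\]
choose $Z$ of minimal dimension $N$. There is one, since $P$ qualifies. We have
\begin{equation}\label{eq:lower}
S(Z)\geq d\theta_m-2(n+1)\delta a .
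\end{equation}
We claim that the curves $B\subset Z$ with $(\xi+\epsilon\Phi)\cdot B<0$ are Zariski dense in $Z$. If $N=1$, this follows from \eqref{eq:lower} for large $m$.

Let $N\geq2$ and suppose that $(\xi+\epsilon\Phi)|_Z$ is pseudo-effective. As $\xi$ is relatively ample, $(\xi+2\epsilon\Phi)|_Z$ is big. So it is represented by an effective cycle $\sum c_iZ_i+Z_{v}$, where the $Z_i$ dominate $C$ and $Z_v$ is vertical. Since $\xi^{N-1}\cdot Z_v\geq0$, we get
\[
\sum c_i\,\xi^{N-1}\cdot Z_i\leq(\xi^N+2\epsilon\,\xi^{N-1}\Phi)\cdot Z,\qquad
\sum c_i\,\xi^{N-2}\Phi\cdot Z_i=\xi^{N-1}\Phi\cdot Z .
\]
So $S(Z_i)\geq S(Z)-2\epsilon$ for some $i$, contradicting minimality. Thus $(\xi+\epsilon\Phi)|_Z$ is not pseudo-effective. It is therefore negative on a covering family of curves, by \cite{BDPP13} and its extension to characteristic $p$ in \cite[Theorem 2.22]{FL17}. This proves the claim.

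\emph{Step 4: these jets are affine lines in $U$.} Let $B$ be a curve as in Step 3. It dominates $C$. Let $y$ be a closed point of $\widehat{Z}$ over the generic point of $B$. Regard $y$ as defined over the function field of a smooth curve $C'\to C$ of degree $e$. For $v\in C'$, use adapted coordinates near $v$ to define
\[
\alpha_v=\min_{i,j}\ \frac{\ord_v z_{ij}(y)}{j}.
\]
For divisible $w$ the pullback of $\OO_P(w)$ to $C'$ is $\OO_{C'}(-w\sum\alpha_v\, v)$. Hence $\sum\alpha_v>\epsilon e$.

Write the jet $y$ as a vector $x(t)=(x_l(t))$ of polynomials of degree at most $m$. The coefficient of $t^j$ in $x_l(t)$ is locally a weight $j$ polynomial in the jet coordinates. So it is a rational section of the pullback of $\mathcal{A}$ with order at least $j\alpha_v$ at each $v$. It must vanish when $j\geq a/\epsilon=m/\delta$. The equations of $Y$ hold for $x(t)$ modulo $t^{m+1}$, so for degree reasons they hold exactly.

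Suppose that $x(t_0)\notin W$ for some $t_0\in\overline{K}$. Then $t_0\neq0$, and after enlarging $C'$ we may view $t_0$ as a rational function on $C'$. Since $\sum_v(\ord_vt_0+\alpha_v)>0$, some $v$ has $\ord_vt_0+\alpha_v>0$. At this $v$, the vector $x(t_0)$ is regular and has the same reduction as $x(0)$. That reduction lies in the open subset $W$ of the cone, a contradiction. So $x(t)$ maps all of $\mathbb{A}^1$ to $W_K$.

The points $y$ are dense in $\widehat{Z}$, and the property just proved is constructible and invariant under rescaling $t$. So it holds on a dense $\mathbb{G}_m$-stable open subset $Z^\circ\subset\widehat{Z}$. We obtain a morphism $\mathbb{A}^1\times Z^\circ\to U_K$ with value $u$ at $t=0$.

\emph{Step 5: dominance.} Let $G\subset U_K$ be the closure of the image. By $\mathbb{G}_m$-invariance it is also the closure of the image of $\{1\}\times Z^\circ$. Suppose that $\dim G\leq n-1$.

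We bound the dimension of the set of $j$-jets of our curves in $U$, as in \cite[Lemma 4.3]{DL99}. Work over $\overline{K}$ and embed a neighborhood of $u$ in an affine space. Fix a $(j-1)$-jet $\gamma(t)$. For the arcs in $G$ that extend $\gamma$, the coefficient of $t^j$ lies in the special fiber of the flat closure of $t^{-j}(G-\gamma(t))$ over $\overline{K}[[t]]$. This fiber has dimension at most $n-1$. By induction, the $j$-jets of our curves form a set of dimension at most $(n-1)j$.

Now let $\sigma$ be as in \eqref{eq:upper}. For each $j\leq m$, it omits at least $j$ of the $nj$ variables $z_{ij'}$ with $i\leq n$ and $j'\leq j$. Since $d_i\geq1$ for these variables, $S(Z)\leq d\theta_m-\theta_m$. Together with \eqref{eq:lower} this gives $\theta_m\leq2(n+1)\delta a$, which is false for large $m$. Hence $G=U_K$.
\end{proof}

\section{Examples}

The cover in Theorem \ref{theo:main} is needed in every characteristic.

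\begin{example}\label{exam:toric}
Let $X$ be the toric Fano surface whose fan has rays $\pm(1,0)$ and $\pm(1,p)$, with torus coordinates $x,y$. It is strongly $F$-regular. The order of $y$ along each boundary divisor is divisible by $p$, so $dy/y$ is a nonzero regular $1$-form on $X^{sm}$. It would vanish, as a section of $\Omega_X$, along every $1$-free curve. By Theorem \ref{theo:jlr}(2) there is no such curve. The cover with function field $k(x,y^{1/p})$ is $\PP^1\times\PP^1$. See \cite{JLR26} for a general discussion of toric varieties.
\end{example}

Nor can the hypothesis on the singularities be relaxed to log canonical or $F$-pure.

\begin{example}\label{exam:cone}
Let $X\subset\PP^3$ be the cone over a smooth plane cubic $E$. It is an lc Fano surface, and it is $F$-pure if $E$ is ordinary. Its smooth locus is a line bundle over $E$, so it has infinite \'etale fundamental group. Also $X$ is not rationally connected. Thus the conclusions of Theorem \ref{theo:main}, Theorem \ref{theo:rc} and Corollary \ref{coro:pi1} all fail.
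\end{example}

\end{document}
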